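\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\eps{\varepsilon}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cK{\mathcal K}
\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cZ{\mathcal Z}
\def\bq{\mathbf q}\def\bv{\mathbf v}\def\be{\mathbf e}\def\bE{\mathbf E}\def\bJ{\mathbf J}
\def\PP{\mathbb P}\def\cl{\mathsf c}\def\sw{\mathsf w}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Breakdown of linear response in Sinai billiards]{Breakdown of linear response in Sinai billiards under small forces}
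\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A periodic Lorentz gas with finite horizon, driven by a small time-reversible force, has a unique steady state, and at zero force its current obeys Ohm's law. We prove that linear response breaks down away from equilibrium. For every smooth table, the modulus of continuity of the current is exactly $t\log(1/t)$, on every open set of small current-carrying isokinetic forces and in every direction. In particular, for a generic such force, of class $C^2$ or $C^{2+\alpha}$ with $\alpha$ small, the current is not a differentiable, or even Lipschitz, function of an added electric field. The logarithm is produced by grazing trajectories whose future repeats their past in reverse order.
\end{abstract}

\maketitle

\section{Introduction}

The periodic Lorentz gas describes an electron that moves in the plane among a periodic array of fixed convex scatterers. Modulo the lattice it is a Sinai billiard on a table $Q=\mathbb T^2\setminus\bigcup_i\mathbf B_i$. Its collision map preserves a smooth measure $\mu_0$, is ergodic \cite{Si70}, and mixes exponentially fast \cite{You98}.

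When an external force acts on the particle and a thermostat keeps its speed fixed \cite{MHB87}, the role of $\mu_0$ passes to an SRB measure, which is singular in general. This is one of the few mechanical models in which a transport law has been derived. Chernov, Eyink, Lebowitz and Sinai \cite{CELS93} proved Ohm's law for a small constant electric field. The steady state was constructed for general small forces in \cite{Ch01,Ch08,DZ13}. Chernov, Zhang and Zhang \cite{CZZ13} computed the current to first order for general time-reversible forces.

All these response formulas are taken at zero force. It is natural to ask whether a steady state that already carries a current also responds linearly. For smooth uniformly hyperbolic attractors it does, by a theorem of Ruelle \cite{Ru97}. For the Lorentz gas, Bonetto, Daems and Lebowitz \cite{BDL00} gave numerical and heuristic arguments that grazing collisions make the current non-differentiable in the field. The smoothness of the current is Open Problem 6 in Dettmann's survey \cite{De14}. The best general result we know is the H\"older continuity of the steady state, due to Demers and Zhang \cite{DZ13}. For unforced billiards, Chernov and Dolgopyat \cite{CD09} proved a log-Lipschitz bound on a diffusion matrix as a function of the position of a scatterer, and Canestrari \cite{Ca26} proved linear response to the opening of a small hole.

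For piecewise expanding interval maps the modulus of continuity is $t\log(1/t)$ \cite{Ke82}, and this cannot be improved \cite{Ba07,BS08}; see the survey \cite{Ba14}. There the singularity is a single point. In two dimensions it is a curve, and the contributions of its points may average out. Wormell \cite{Wo22a,Wo22b} made this precise for Lozi maps. She showed that the formal response converges if the SRB measure, conditioned on the singular line, equidistributes fast enough under iteration, and she gave numerical evidence that it does.

In this paper we determine the modulus of continuity for the reversible isokinetic forces of \cite[Example 3]{CZZ13}, a class that contains the thermostatted electric field. It is $t\log(1/t)$, and linear response fails for a generic current-carrying force. As far as we know, this is the first proof that linear response can fail for a forced Sinai billiard.

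The reason is time reversal. A change of size $t$ in the force creates or destroys the trajectories that pass within distance about $t$ of a scatterer. In the steady state these trajectories have a typical past, which drifts along the current. Suppose that a positive fraction of them are \emph{palindromic}, so that the future shadows the time-reversed past. They then drift against the current for about $\log(1/t)$ collisions, and this changes the current by about $t\log(1/t)$. No symmetry of the table makes grazing trajectories palindromic. Our main construction shows that an arbitrarily small change of the force does so, on a Cantor set that has positive measure for the trace of the steady state on the grazing curve.

\medskip
\noindent{\bf Structure of the paper.} In \S2 we state the assumptions, the main theorems and two applications. In \S3 we collect the properties of the collision map that we need. In \S4 we derive a finite-time response formula and prove the upper bound. In \S5 we construct the palindromic trajectories. In \S6 we compute their contribution to the response and finish the proofs.

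\section{Main results}

\subsection{Assumptions}
Write $\bv=(\cos\theta,\sin\theta)$, $\bv^\perp=(-\sin\theta,\cos\theta)$ and $\cI(\bq,\theta)=(\bq,\theta+\pi)$.

\smallskip
\noindent\textbf{(A1)} (\textbf{Table}) \emph{The scatterers have disjoint closures and $C^\infty$ boundaries of positive curvature $\cK$. Every line in the plane meets the interior of a scatterer.}

\smallskip
\noindent\textbf{(A2)} (\textbf{Isokinetic force}) \emph{Collisions are elastic. Between collisions the force is $F\bv^\perp$, that is,}
\[
\dot\bq=\bv,\qquad \dot\theta=F(\bq,\theta).
\]

\noindent\textbf{(A3)} (\textbf{Time-reversibility}) \emph{$F\circ\cI=-F$.}

\smallskip
Fix $\alpha\in[0,\alpha_0]$. Let $\cF$ be the closure in $C^{2+\alpha}(\mathbb T^2\times S^1)$ of the smooth functions satisfying (A3). It is a separable Banach space. For $\alpha=0$ it consists of all reversible $C^2$ forces, which is the regularity assumed in \cite{Ch01,Ch08,DZ13}.

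\smallskip
\noindent\textbf{(A4)} (\textbf{Smallness}) \emph{$F$ belongs to $\cB=\{F\in\cF:\|F\|_{C^2}<\eps\}$.}

\smallskip
The constants $\alpha_0>0$ and $\eps>0$ are small and depend only on $Q$. For $F\in\cB$ the collision map $T=T_F$ has a unique SRB measure $\mu_F$ \cite{Ch01}. Let $\hat\mu_F$ be the corresponding invariant probability measure of the flow. The steady state current is $\hat\bJ(F)=\hat\mu_F(\bv)$.

\subsection{Main results}
Our first theorem is the upper bound.

\begin{theorem}\label{upper}
There is $C>0$ such that for all distinct $F,F'\in\cB$ and all $g\in C^1(\mathbb T^2\times S^1)$,
\[
|\hat\mu_F(g)-\hat\mu_{F'}(g)|\le C\|g\|_{C^1}\,\delta\log(1/\delta),\qquad \delta=\|F-F'\|_{C^1}.
\]
\end{theorem}

The bound is sharp as soon as $g$ distinguishes the steady state from its time reversal. Put
\[
\cB_g=\{F\in\cB:\ \hat\mu_F(g)\ne\hat\mu_F(g\circ\cI)\}.
\]
This set is open. For $g=\be\cdot\bv$ it is the set where $\be\cdot\hat\bJ\neq0$. In the next two theorems $g$ is any $C^1$ function, and $X\in\cF$ is any force that does not vanish identically on $Q\times S^1$.

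\begin{theorem}\label{lower}
For every nonempty open set $\cU\subset\cB_g$ there is $c>0$ such that, for all sufficiently small $t>0$, some $F\in\cU$ satisfies
\[
|\hat\mu_{F+tX}(g)-\hat\mu_F(g)|\ge c\,t\log(1/t).
\]
\end{theorem}

\begin{theorem}\label{generic}
Let $\omega$ be a positive function with $\omega(t)=o(t\log(1/t))$ as $t\to0$. For a residual set of $F\in\cB_g$,
\[
\limsup_{t\to0^+}\frac{|\hat\mu_{F+tX}(g)-\hat\mu_F(g)|}{\omega(t)}=\infty .
\]
In particular, for a residual set of $F\in\cB_g$, the function $t\mapsto\hat\mu_{F+tX}(g)$ is neither differentiable nor Lipschitz at $t=0$.
\end{theorem}

\subsection{Applications}\

\smallskip
\noindent\textbf{Example 1. Electric field with thermostat.}
A constant field $\bE$ with a Gaussian thermostat corresponds to $F_\bE=\bE\cdot\bv^\perp$. Fix a unit vector $\be$, and put
\[
J_F(E)=\be\cdot\hat\bJ(F+F_{E\be}).
\]
Thus $J_0$ is the current of the model in \cite{CELS93}.

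\begin{corollary}\label{field}
For a residual set of $F\in\cF$ the following holds. In the open set of $E$ where $J_F(E)$ is defined and nonzero, $J_F$ has unbounded difference quotients at a residual set of points.
\end{corollary}

By Ohm's law and Theorem \ref{upper}, this open set contains any given compact interval of sufficiently small nonzero fields, once $F$ is small enough. So the non-differentiability predicted in \cite{BDL00} does occur after an arbitrarily small generic reversible perturbation of the force.

\smallskip
\noindent\textbf{Example 2. Steady states that produce entropy.}
The entropy production rate is $-\hat\mu_F(F_\theta)$.

\begin{corollary}\label{entropy}
Fix $X$ as above. For a residual subset of the forces $F\in\cB$ with nonzero entropy production, there is a $C^\infty$ observable $g$ such that $t\mapsto\hat\mu_{F+tX}(g)$ is not differentiable at $0$.
\end{corollary}

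\begin{remark}
Genericity is meant in the sense of Baire, and our construction uses velocity-dependent forces of finite smoothness. We do not decide whether $J_0$ itself is differentiable at nonzero field, nor what happens for a generic $C^\infty$ force.
\end{remark}

\section{Preliminary properties of $T_F$}

From now on $c$ and $C$ denote positive constants that depend only on $Q$, unless we say otherwise, and $\asymp$ means equality up to such a factor. Constants with a prime may depend on other data that have already been fixed. We decrease $\eps$ finitely many times.

\subsection{Linearized dynamics}
The collision space $M$ has the usual coordinates $z=(r,\varphi)$, and $d\mu_0=c\cos\varphi\,dr\,d\varphi$. The involution $I(r,\varphi)=(r,-\varphi)$ conjugates $T$ to $T^{-1}$. A \emph{flight} is the part of a trajectory between consecutive collisions. Its length $\tau$ lies in a fixed interval $[\tau_{\min},\tau_{\max}]$. We do not count a tangency as a collision.

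Consider a variation of a trajectory, accompanied by a variation $X$ of the force. Let $y$ be its normal component, with the sign reversed at each collision. Between collisions,
\begin{equation}\label{jacobi}
\ddot y=F_\theta\,\dot y+(F_\bq\cdot\bv^\perp-F^2)\,y\pm X .
\end{equation}
At a collision $y=\pm\cos\varphi\,dr$ is continuous, and $\dot y$ jumps by $\cR y$, where $\cR=(2\cK+O(\eps))/\cos\varphi$. Just after the collision, $\dot y=\pm(d\varphi+(\cK+O(\eps))dr)$. Taking $X=0$ and $Tz=(r_1,\varphi_1)$ gives, as in \cite{Ch01},
\begin{equation}\label{DT}
D_zT=\frac{-P}{\cos\varphi_1},\qquad
P=\begin{pmatrix}\tau\cK+\cos\varphi&\tau\\ \tau\cK\cK_1+\cK\cos\varphi_1+\cK_1\cos\varphi&\tau\cK_1+\cos\varphi_1\end{pmatrix}+O(\eps).
\end{equation}
The entries of $P$ lie between two positive constants. Hence the derivative of any composition $T_{F_{n-1}}\circ\dots\circ T_{F_0}$ has four entries of the same sign and of comparable size, and its norm is multiplicative up to a bounded factor. This norm lies between $C^{-n}$ and $C^n$ times $\prod_{i=1}^n1/\cos\varphi_i$. It is at least $ce^{\lambda n}$, where $\lambda=\lambda(Q)>0$.

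The Jacobian of $T$ with respect to $\mu_0$ is $\exp\int F_\theta$, where the integral is over the flight \cite[Lemma 3.2]{CZZ13}. So the Jacobian $\cJ_k$ of $T^k$ is $e^{O(\eps k)}$. By reversibility, $T^k\mu_0$ has density $\rho_k=\cJ_k\circ I$.

The \emph{clearance} $\cl(z)$ of the flight from $z$ is the minimum of $\cos\varphi$, $\cos\varphi_1$, and the distance from the flight to the scatterers other than the two it joins. The flight is \emph{regular} if $\cl(z)>0$. Clearance is stable in the following sense.
\begin{equation}\label{stable}
\parbox{0.85\textwidth}{If $\cl(z)\ge w$, then moving $z$, and changing $F$ in $C^0$, by at most $cw^2$ gives a flight between the same scatterers with clearance at least $w/2$.}
\end{equation}

\begin{lemma}\label{shadow}
There is $A=A(Q)$ with the following property. Let $z_{i+1}=T_{F_i}z_i$, $0\le i<n$, have clearances at least $w$, where $w\le\frac12$. Let $\Lambda_i$ be the norm of the derivative of the first $i$ steps. Let $z'_{i+1}=T_{F_i'}z'_i$ and $\delta=|z_0-z_0'|+\max_i\|F_i-F_i'\|_{C^0}$. Suppose that $\delta\Lambda_n\le w^{2A}$ and $\sum_i\|F_i-F'_i\|_{C^1}\le1$. Then
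\[
|z_i-z_i'|\le w^{-A}\Lambda_i\delta,\qquad \cl(z_i')\ge\cl(z_i)/2,\qquad \Lambda_i'\asymp\Lambda_i .
\]
If $\|F_i\|_{C^d}\le S$ for all $i$, with $S\ge1$, then the derivative of order $l\le d$ of the composition at $z_0$ is at most $(S/w)^{C(d)}\Lambda_n^l$.
\end{lemma}

\begin{proof}
In the range \eqref{stable}, the derivatives of $T$ are bounded by powers of $1/w$ and of the norm of the force. Also $T$ is Lipschitz in $F\in C^0$, with constant $w^{-C}$. Therefore
\[
z'_{i+1}-z_{i+1}=\bar D_i(z_i'-z_i)+O(w^{-C}\delta),
\]
where $\bar D_i$ is the mean of $DT_{F_i}$ over the segment $[z_i,z_i']$. The entries and the determinant of $\bar D_i$ agree with those of $DT_{F_i}(z_i)$ up to a factor
\begin{equation}\label{factor}
1+O\big(\cl(z_i)^{-C}|z_i-z_i'|\big).
\end{equation}
The entries have one sign, so these factors multiply along matrix products. Since $\sum_{l\le i}\Lambda_l\le C\Lambda_i$, the first two claims follow by induction on $i$. Changing the force in $P$ gives a further factor $1+O(\|F_i-F'_i\|_{C^1})$, which proves the third.

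For the last claim use the chain rule and induction on $l$. For $l\ge2$ the derivative is a sum over $i<n$ of terms bounded by $(\Lambda_n/\Lambda_i)(S/w)^{C(d)}\Lambda_i^l$.
\end{proof}

\subsection{Standard families}
An \emph{unstable curve} is an increasing curve in $M$ whose slope and curvature obey the usual fixed bounds. \emph{Stable curves} are their images under $I$. A \emph{standard family} is a finite measure $\cG=\int\cG_\iota\,d\iota$, where each $\cG_\iota$ has a regular density on a homogeneous unstable curve $W_\iota$; see \cite[Chapter 7]{CM06} and \cite{Ch08}. In particular that density is constant up to a bounded factor. Let $|\cG|$ be the total mass, and put $\cZ(\cG)=\int|\cG_\iota|/|W_\iota|\,d\iota$. If a set $Y$ meets each unstable curve in a bounded number of arcs of length at most $w$, then
\begin{equation}\label{thin}
\cG(Y)\le Cw\,\cZ(\cG).
\end{equation}
The measure $\mu_0$ is a standard family with $\cZ\le C$. Given an observable $g$, let $f(z)$ be the integral of $g$ over the flight from $z$. We use the following known facts.

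\begin{lemma}\label{known}
There is $\vartheta<1$ such that the following hold uniformly for $F\in\cB$.
\begin{enumerate}
\item[(a)] \emph{(Growth)} $T^n\cG$ is a standard family, and $\cZ(T^n\cG)\le C(\vartheta^n\cZ(\cG)+|\cG|)$. The same holds for compositions of $n$ maps $T_{F_i}$ with $F_i\in\cB$.
\item[(b)] \emph{(Equidistribution)} If $\|g\|_{C^1}\le1$ and $f_0=f-\mu_F(f)$, then
\[
|\cG(f_0\circ T^n)|\le C\cZ(\cG)\vartheta^n,\qquad
\cG\Big(\Big|\sum_{i<n}f_0\circ T^i\Big|^2\Big)\le C\cZ(\cG)\,n .
\]
\item[(c)] \emph{(Crossing)} Given $\delta_0>0$, there are $n_*$ and $c_*>0$ such that the following holds for small $\eps$. If $W$ is unstable and $W'$ is stable, both of length at least $\delta_0$, then $T^{n_*}z\in W'$ for some $z\in W$. The clearances along this orbit, and the distances from $z$ and $T^{n_*}z$ to the ends of the curves, are at least $c_*$.
\end{enumerate}
\end{lemma}

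Parts (a) and (b) are the growth lemma and the standard consequences of the coupling lemma \cite{Ch01,Ch08}. Part (a) is obtained by iterating one-step estimates that hold with common cones and constants for all $F\in\cB$ (conditions (H1)--(H5) of \cite{DZ13}), so it applies to compositions. For $F=0$, part (c) follows from mixing and from the fact that every long curve properly crosses one of finitely many Cantor rectangles \cite[Chapter 7]{CM06}. It concerns transverse intersections along finite regular orbits, for a compact family of curves, so it persists for small $F$.

We fix $\delta_0=\delta_0(Q)$ small. By (a) and (c), any unstable curve is joined to any stable curve by regular orbits of every sufficiently large length. By (a) and \eqref{thin}, the points $z_k=T^kz$ satisfy
\begin{equation}\label{bulk}
\mu_0\{\cl(z_k)<w\}\le Cw,\qquad \mu_0\{\cos\varphi_k<w\}\le Cw^2 .
\end{equation}

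\begin{lemma}\label{trace}
Let $Y$ be a union of $l$ arcs of a homogeneous unstable curve $W$. For all $k,n\ge0$,
\[
\int_Y\cJ_k\,|dz|\le Ce^{C\eps n}(l\vartheta^n+|Y|).
\]
If $|W|\ge\delta_0$, then $\int_W\cJ_k\,|dz|\asymp1$.
\end{lemma}

\begin{proof}
For any unstable curve $V$, the $w$-neighborhood of $IV$ has $T^k\mu_0$-measure at most $Cw$, by \eqref{thin}. The density $\rho_k$ is bounded, and continuous outside finitely many increasing curves. Letting $w\to0$ gives $\int_V\cJ_k\cos\varphi\,|dz|\le C$. Now $T$ cuts $V$ into a bounded number of curves and expands it by a factor $\asymp1/\cos\varphi_1$. Hence $\int_V\cJ_k\,|dz|\le C$ as well.

Length on $Y$ is a standard family $\cG$ with $\cZ(\cG)=l$. If $k\ge n$, apply the last bound to each curve of $T^n\cG$. This gives $\int_Y\cJ_k\,|dz|\le Ce^{C\eps n}\cZ(T^n\cG)$, and Lemma \ref{known}(a) applies. If $k<n$ the claim is trivial.

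For the lower bound we may assume $k\geq n_*$. Half of the mass of $T^{k-n_*}\mu_0$ lies on curves of length at least $\delta_0$. By Lemma \ref{known}(c), the $w$-neighborhood of $IW$ has $T^k\mu_0$-measure at least $cw$. Let $w\to0$ again.
\end{proof}

\subsection{Grazing trajectories}
Let $\Gamma$ be the set of unit vectors tangent to the scatterers, parametrized by arclength. The flight through $x\in\Gamma$ is its \emph{tangent flight}. The two \emph{halves} of $x$ are the forward trajectories of $x$ and of $\cI x$. Their collisions are $z_i^+(x)$ and $z_i^-(x)$, $i\ge1$. So the minus half is the time-reversed past.

The trajectories leaving $\Gamma$ form a diverging family. The set $z_1^\pm(\Gamma)$ is a finite union of unstable curves, on which $dx\asymp\cos\varphi\,|dz|$. Hence the image of $dx$ is dominated by a standard family with $\cZ\le C$, and
\begin{equation}\label{graze}
|\{x\in\Gamma:\cl(z^\pm_i(x))<w\}|\le Cw\qquad(i\ge1).
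\end{equation}
The same bound holds for the set of $x$ whose tangent flight comes within $w$ of $\Gamma$ at a second scatterer.

Suppose that a flight narrowly misses a scatterer. Let $p\ge0$ be the distance, and let $x\in\Gamma$ be the tangent vector at the nearest boundary point, oriented along the flight. The pair $(x,p)$ determines the flight, and $d\mu_0=\varpi\,dx\,dp$ with $\varpi\asymp1$. The function $p$ varies at a rate $\asymp1$ along unstable curves. For fixed small $p$ we define the \emph{trace measure}
\[
d\nu_k^p=\rho_k\,\varpi\,dx .
\]
We regard it both as a measure on $\Gamma$ and as a measure on the trajectories whose $k$th flight has coordinates $(x,p)$. By \eqref{bulk} and Fatou's lemma, $\nu_k^0(\Gamma)\le C$.

\section{A finite-time response formula}

Fix $g$ with $\|g\|_{C^1}\le1$ and an integer $N$. Put $n=2N$ and
\[
\Phi=\frac1N\sum_{i=N}^{n-1}f(z_i),\qquad \cE(F)=\mu_0(\Phi).
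\]
By Lemma \ref{known}(b),
\begin{equation}\label{approx}
\cE(F)=\mu_F(f)+O(\vartheta^N).
\end{equation}
We differentiate $\cE$ by integrating by parts, in the spirit of \cite[Chapter 5]{CD09}.

Let $F_t$ be a smooth path in $\cB$ with $\|\partial_tF_t\|_{C^1}\le1$. Consider the open set of pairs $(z_0,t)$ whose first $n$ flights are regular. There $(r_0,r_n,t)$ are local coordinates, by \eqref{DT}. Let $\cV$ be the vector field $\partial_t$ in these coordinates. It varies the force while keeping both ends of the trajectory fixed. Its divergence is taken with respect to $d\mu_0\,dt$.

\begin{lemma}\label{variation}
We have $|\cV z_i|+|\cV\Phi|\le C$ and $|\dv\cV|\le C\sum_{i=0}^n1/\cos\varphi_i$. At every narrow miss, $|\cV p|\le C$.
\end{lemma}

\begin{proof}
Let $y_i$ be the value at the $i$th collision of the solution of \eqref{jacobi} given by $\cV$. Then $y_0=y_n=0$. Solving \eqref{jacobi} on each flight and using the jump condition gives
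\begin{equation}\label{tri}
\big(\cR_i+\tau_{i-1}^{-1}+\tau_i^{-1}+O(\eps)\big)y_i-\big(\tau_{i-1}^{-1}+O(\eps)\big)y_{i-1}-\big(\tau_i^{-1}+O(\eps)\big)y_{i+1}=O(1).
\end{equation}
Since $\cR_i\ge c/\cos\varphi_i$, this system is diagonally dominant. Hence $|y_i|\le C$, and then $|y_i|\le C\cos\varphi_i$. It follows that $y$, $\dot y$, $\cV z_i$, $\cV\tau_i$ and $\cV\Phi$ are bounded. At the point of closest approach, $\cV p=\pm y$.

Next, $\dv\cV=\cV\log(\cos\varphi_0/|\partial r_n/\partial\varphi_0|)$. By \eqref{DT}, $|\partial r_n/\partial\varphi_0|$ is an entry of $P_{n-1}\cdots P_0$ divided by $\prod_{i=1}^n\cos\varphi_i$. The entries of $P_i$ are bounded below, and they are functions of $(z_i,\tau_i,z_{i+1},t)$ with bounded derivatives. So the logarithmic derivative of the matrix entry is $O(n)$. Each cosine contributes $O(1/\cos\varphi_i)$.
\end{proof}

Suppose that the trajectory of $x\in\Gamma$ has no other tangency. Then \eqref{jacobi} has a unique bounded solution along it. Let $b(F,x)$ be the resulting displacement at $x$, counted away from the scatterer. By reversibility, $b(F,\cI x)=b(F,x)$. The inverse of the matrix in \eqref{tri} has positive entries that decay exponentially off the diagonal, uniformly in the trajectory. This gives the following.
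\begin{equation}\label{local}
\parbox{0.85\textwidth}{Along the path $G+tX$, the value of $\cV p$ in flight $k$ is close to $b(F,x)$, provided that $G$ is close to $F$, the flight is close to $(x,0)$, and $k$ and $n-k$ are large. In particular $b$ is continuous where it is defined.}
\end{equation}

\begin{proposition}\label{formula}
The function $t\mapsto\cE(F_t)$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{response}
\frac d{dt}\cE(F_t)=\int_M(\cV\Phi+\Phi\dv\cV)\,d\mu_0+\sum_{k=0}^{n-1}\int_\Gamma\Phi\,\cV p\,d\nu_k^0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Let $\chi_\delta$ be the product of the factors $\chi(\cos\varphi_i/\delta)$, $0\le i\le n$, and of the factors $\chi(p/\delta)$ over all narrow misses in the $n$ flights. It is $C^1$ and vanishes near the singular orbits. Hence
\[
\frac d{dt}\int\chi_\delta\Phi\,d\mu_0=\int\big[\chi_\delta(\cV\Phi+\Phi\dv\cV)+\Phi\,\cV\chi_\delta\big]d\mu_0 .
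\]
Integrate in $t$ and let $\delta\to0$. The first part converges by Lemma \ref{variation} and \eqref{bulk}. Differentiating a factor $\chi(\cos\varphi_i/\delta)$ gives a term $O(\delta^{-1}\delta^2)$, which disappears. For a factor $\chi(p/\delta)$ in flight $k$, use the coordinates $(x,p)$. Almost every $x$ has no other tangency, by \eqref{graze}, so dominated convergence gives the $k$th term of the sum. The right side of \eqref{response} is $O(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Apply Proposition \ref{formula} to the segment from $F$ to $F'$. With \eqref{approx}, it shows that $\mu_F(f)$ changes by at most $C(N\delta+\vartheta^N)$. Take $N=\lceil C\log(1/\delta)\rceil$. Finally, $\hat\mu_F(g)=\mu_F(f)/\mu_F(\tau)$, and $\tau$ is the function $f$ associated with $g=1$.
\end{proof}

\section{Palindromic grazing trajectories}

Fix $X$ as in Theorem \ref{lower}, normalized so that $\|X\|_{C^2}\le\frac12$. This section proves the following statement.

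\begin{proposition}\label{palin}
Let $\cU\subset\cB$ be open and nonempty, and let $\eta>0$. There are $F_*\in\cU$, a closed arc $\gamma\subset\Gamma$, a set $K\subset\gamma$, integers $n^\pm\ge1$, and numbers $m,C_*>0$ and $b\ne0$ with the following properties. Put $\bar\gamma=\gamma\cup\cI\gamma$ and $\bar K=K\cup\cI K$.
\begin{enumerate}
\item[(i)] The tangent flights of $F_*$ through $\gamma$ have no other tangency.
\item[(ii)] For the force $F_*$, all $x\in K$ and all $i\ge1$,
\[
|z^+_{n^++i}(x)-z^-_{n^-+i}(x)|\le C_*e^{-\lambda i/2}.
\]
Along either half, the $i$th clearance is at least $e^{-i/2}/C_*$, and the derivative of the first $i$ steps has norm at most $C_*e^{Ci}$. Corresponding clearances and norms on the two halves agree up to the factor $C_*$.
\item[(iii)] For every force near $F_*$, all small $p\ge0$ and all large $k$,
\[
\nu_k^p(\bar\gamma)\asymp m,\qquad \nu_k^p(\bar\gamma\setminus\bar K)\le\eta m .
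\]
\item[(iv)] If in addition $n-k$ is large and the force varies in the direction $X$, then $\cV p/b\in[\frac12,2]$ on $\bar\gamma$.
\end{enumerate}
The constant $C$ in {\rm(ii)} and the implied constant in {\rm(iii)} depend only on $Q$.
\end{proposition}

We first make a single grazing trajectory palindromic. Then we correct its neighbors at finer and finer scales, and discard those that come too close to another tangency. The discarding rule is of the kind used in \cite{BC85}.

\subsection{Steering}
Let $(r,\phi(r))$ be an unstable curve, and let $\bq(r,\ell)$ be the position at time $\ell$ on the flight from $(r,\phi(r))$. We call $[\frac14\tau_{\min},\frac34\tau_{\min}]$ the \emph{window}. Fix a smooth function $\chi_0(\ell)$ that rises from $0$ to $1$ on $[\frac13\tau_{\min},\frac23\tau_{\min}]$. For a small compactly supported function $\delta(r)$, the \emph{steered flight} is
\[
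\tilde\bq(r,\ell)=(1-\chi_0(\ell))\,\bq(r,\ell)+\chi_0(\ell)\,\bq(r+\delta(r),\ell).
\]
It starts as the flight $r$ and ends as the flight $r+\delta(r)$. Let $\tilde\theta$ be its direction. For $\ell$ in the window and $|\upsilon|\le\beta<1$, put $\Xi(r,\ell,\upsilon)=(\tilde\bq,\tilde\theta+\upsilon)$.

\begin{lemma}\label{steer}
Let $d\ge3$ and $S\ge2$. Suppose that $F,\phi,\delta$ are smooth, $\|F\|_{C^d},\|\phi\|_{C^d}\le S$, and $\|\delta\|_{C^2}\le S^{-C}$. Then $\Xi$ is a local diffeomorphism, and it is injective over every arc of length $S^{-C}$. Suppose that $\Xi$ is injective and that its image is disjoint from the reversed image. Then there is a smooth $h\in\cF$, supported in these two images, such that the steered flights are trajectories of $F+h$ in the window. Moreover
\[
\|h\|_{C^0}\le S^C\|\delta\|_\infty,\quad
\|h\|_{C^2}\le S^C\sum_{l=0}^2\beta^{l-2}\|\delta^{(l)}\|_\infty,\quad
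\|h\|_{C^d}\le\Big(\frac{S(1+\|\delta\|_{C^d})}\beta\Big)^{C}.
\]
Here $C$ depends on $Q$ and $d$. The same holds for a finite union of curves.
\end{lemma}

\begin{proof}
In the window, $|\partial_r\bq\wedge\partial_\ell\bq|=|y|\asymp1$. This gives the first claim. Let $h_0(r,\ell)$ be the curvature of the steered flight minus $F(\tilde\bq,\tilde\theta)$. It is a $C^d$ function of $(\tilde\bq,\partial_\ell\tilde\bq,\partial_\ell^2\tilde\bq)$ that vanishes on unsteered flights. Define $h\circ\Xi=h_0(r,\ell)\chi_1(\upsilon/\beta)$, where $\chi_1$ is a bump function with $\chi_1(0)=1$, and extend $h$ by (A3).

The functions $\bq$, $\partial_\ell\bq=\bv$ and $\partial_\ell^2\bq=F\bv^\perp$ all have $C^d$ norm at most $S^C$. So no derivative is lost, and the bounds follow from the chain rule.
\end{proof}

\subsection{One palindromic trajectory}
A shortest segment between two scatterers in the plane is a regular hyperbolic orbit of period two for the unforced billiard. For $F\in\cB$ it continues to an orbit $O$. Fix $o\in O$. The orbit is its own reversal, so its multipliers are $\Theta>1$ and $1/\Theta$.

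\begin{lemma}\label{seed}
There are a smooth force $F_0\in\cU$, a point $x_0\in\Gamma$ and integers $n^\pm\ge1$ with the following properties. The trajectory of $x_0$ has no other tangency, and $b(F_0,x_0)\ne0$. Both points $z^\pm_{n^\pm}(x_0)$ lie on the local stable manifold of $o$, and
\begin{equation}\label{ratio}
\lim_{i\to\infty}\frac{\partial_xr(z^+_{n^++i})}{\partial_xr(z^-_{n^-+i})}(x_0)=1 .
\end{equation}
\end{lemma}

\begin{proof}
We start from a smooth force in $\cU$ and make four arbitrarily small changes. Two of them are of the following kind. Near a short segment of a flight, add to $F$ a small nonnegative cutoff function times the signed distance from the segment, and extend by (A3). The segment remains a trajectory, and the coefficient of $y$ in \eqref{jacobi} increases along it. We call this \emph{defocusing}.

\emph{Step 1: a second periodic orbit.} By Lemma \ref{known}, $O$ has a regular transverse homoclinic orbit. So there is another regular periodic orbit $O'$, with unstable multiplier $\Theta'$. Defocusing along $O'$ increases the modulus of the trace of its monodromy and keeps the determinant fixed. We may therefore assume that $\log|\Theta'|/\log\Theta$ is irrational.

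\emph{Step 2: a grazing connection.} By Lemma \ref{known}, there is an interval of $\Gamma$ whose trajectories meet $\{X\ne0\}$. By \eqref{graze} and the Borel--Cantelli lemma, it contains a set $\Gamma'$ of positive length whose points have no other tangency and satisfy $\cl(z_i^\pm(x))\ge c'i^{-2}$ for all $i$. Let $x_1\in\Gamma'$ be a density point, and let $Y_n$ be the interval of length $e^{-\sqrt n}$ centered at $x_1$.

Let $n$ be large. For $i\ge n/2$, the image under $z_i^+$ of normalized length on $Y_n$ has $\cZ\le C$. Hence some $x\in\Gamma'$ in the middle half of $Y_n$ satisfies
\[
\cl(z_i^+(x))\ge c\,e^{-\lambda(n-i)/2}
\]
for $n/2\le i\le n$, and so for all $i\le n$. By \eqref{stable} and backward contraction, $z_n^+(x)$ lies on an arc of $z_n^+(Y_n)$ of length $\delta_0$ along whose preimages all clearances are at least $c'n^{-2}/2$. Apply Lemma \ref{known}(c) to this arc and to a fixed compact regular arc of the stable manifold of $O'$. We obtain $x^+\in Y_n$ whose plus half converges to $O'$, with all clearances at least $c'n^{-2}/2$. In the same way we obtain $x_0\in Y_n$ whose minus half converges to $O$.

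Now steer the flights from $z_1^+(x)$, for $x$ near $x_1$, so that the flight of $x_0$ ends as that of $x^+$. We take $\beta=e^{-\sqrt n/4}$, and for $\delta$ a bump of width $\beta$ and height $O(\beta^4)$. Then $\|h\|_{C^2}=O(\beta^2)$ and $\|h\|_{C^3}=O(\beta^{-C})$. So $h\to0$ in $\cF$ if $\alpha_0$ is small. A trajectory that meets $\supp h$ has passed near $x_1$ just before, or passes near $\cI x_1$ just after, with clearance $O(\sqrt\beta)\ll n^{-2}$. So $O$ and $O'$ avoid $\supp h$, and our two halves meet it only at the intended place. For the new force, the plus half of $x_0$ converges to $O'$, the minus half converges to $O$, and the trajectory meets $\{X\neq0\}$.

\emph{Step 3: making $b$ nonzero.} The bounded solution $y$ of \eqref{jacobi} along this trajectory is not identically zero. Choose a short segment on which $y\ne0$. The trajectory converges to different periodic orbits at its two ends. So a small neighborhood of the segment is not visited again in either direction, and it avoids $O$ and $O'$. The Green function of \eqref{jacobi} has one sign, so defocusing along this segment changes $b(F,x_0)$ at a nonzero rate. We may therefore assume that $b(F,x_0)\ne0$.

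\emph{Step 4: matching the derivatives.} For a half with $z_k$ on the local stable manifold of $o$, put
\[
\Pi=\lim_{i\to\infty}\Theta^{-i}\partial_xr(z_{k+2i})\ne0 .
\]
Replacing $k$ by $k+2$ multiplies $\Pi$ by $\Theta$. Let $\Pi^-$ be the value for the minus half of $x_0$.

Fix a regular orbit from the local unstable manifold of $O'$ to the local stable manifold of $o$. By the inclination lemma there are points $x_l\to x_0$ whose plus halves follow that of $x_0$ for $2l$ turns around $O'$, then follow the connecting orbit, and converge to $O$. Their clearances are bounded below. By exponential convergence near $O'$, the ratio $\Pi(x_l)/\Theta'^{\,2l}$ has a nonzero limit. Connecting orbits of both parities exist, and each collision reverses the sign of $\partial_xr$. So we can give this limit the sign of $\Pi^-$. By Step 1, along a subsequence $\Pi(x_l)/\Pi^-$ is a power of $\Theta$ times $1+o(1)$.

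Steer the flights from $z_1^+(x)$ once more. Now $\beta$ is fixed and small, and $\delta$ is a fixed bump times an affine function with coefficients $o(1)$. Choose the two coefficients so that the flight of $x_0$ ends as that of $x_l$, and the factor $1+o(1)$ is cancelled. As in Step 2, $\supp h$ is met only at the intended place. Choose $n^\pm$ to absorb the power of $\Theta$. By \eqref{local}, $b$ remains nonzero.
\end{proof}

\subsection{The inductive construction}
We choose constants $C_1$, $B$, $d$ large and $\kappa$ small, in this order, and then require $\eps\ll\kappa$. They depend only on $Q$, and $B$ is an even integer. The construction has stages $j\ge j_0$, where $j_0$ is very large and is chosen last. Put $n_0=Bj_0$.

At stage $j$ we write $n=Bj$. The notation $Y\lesssim Y'$ means $Y\le e^{C\kappa n}Y'$ with $C=C(Q,B,d)$. Since $j_0$ is large, it absorbs all constants that depend on $F_0$ and $x_0$.

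At stage $j$ we make the two halves hit the same boundary point at collision $n$, by steering the plus half in the much earlier flight $j$. This defines a force $h_j$. Put
\[
F^{(j)}=F_0+\sum_{j_0\le l\le j}h_l,
\]
so that $F^{(j)}=F_0$ for $j<j_0$. The late corrections have large high derivatives. We therefore work with model trajectories that ignore them, and we check afterwards that the model trajectories never meet them.

Renumber the collisions so that $a_0^\pm(x)=z^\pm_{n^\pm}(x)$, computed with $F_0$, has index $0$. Let $T_i$ be the collision map of $F^{(\lfloor2\kappa i\rfloor)}$, and put
\[
a^\pm_{i+1}=T_i\circ a_i^\pm,\qquad \Lambda_i(x)=\|D(T_{i-1}\circ\dots\circ T_0)(a_0^-(x))\| .
\]
Since $2\kappa B<1$, the maps $T_i$ with $i\le n$ are known before stage $j$.

Let $\gamma$ be the interval centered at $x_0$ for which $a^-_{n_0}(\gamma)$ has length $3\delta_0$. Let $\tilde\gamma$ be the concentric interval of twice the length. For $k\ge n_0$ put
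\[
K_k=\{x\in\gamma:\ \cl(a_i^-(x))\ge e^{-\kappa i}\text{ and }\Lambda_i(x)\le e^{C_1i}\text{ for }n_0\le i\le k\},\qquad K=\bigcap_kK_k .
\]
Up to time $n_0$ the orbits stay near $O$, so $K_{n_0}=\gamma$.

\smallskip
\emph{The initial estimate.} We claim that
\begin{equation}\label{base}
|a^+_{n_0}(x)-a^-_{n_0}(x)|\le C'n_0/\Lambda_{n_0}(x)\qquad(x\in\tilde\gamma).
\end{equation}
There are smooth coordinates $(u,v)$ near $o$ in which $T_{F_0}^2$ has the classical form
\[
(u,v)\mapsto\big(\Theta u\,(1+O(uv)),\ \Theta^{-1}v\,(1+O(|u|+|v|))\big).
\]
To obtain them, straighten the invariant manifolds and linearize the map on the unstable one. Then multiply $u$ by a function of $v$ so that the transverse derivative along the stable manifold is constant.

While an orbit stays in this chart, $|u_lv_l|\le C'|u_0|$. Hence $u_l=\Theta^lu_0(1+O(l|u_0|))$ and $v_l=O(\Theta^{-l})$. By \eqref{ratio}, $u(a_0^+(x))-u(a_0^-(x))=O(|x-x_0|^2)$, and on $\tilde\gamma$ we have $|x-x_0|=O(\Theta^{-n_0/2})$. The orbits are outside the chart for a number of steps that is bounded independently of $n_0$. This proves \eqref{base}.

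\smallskip
\emph{The inductive statement.} Put $\varrho=e^{-4A\kappa n}$. For $x_1\in K_n$, let $I_j(x_1)$ be the interval around $x_1$ on which $r(a_n^-(x))$ stays within $\varrho$ of its value at $x_1$. Define $\frac12I_j(x_1)$ in the same way with $\varrho/2$. Lemma \ref{shadow} applies on $I_j(x_1)$. Since $B$ is large, $I_j(x_1)\subset\frac12I_{j-1}(x_1)$ for $j>j_0$.

We construct diffeomorphisms $\Psi_j$ of $\tilde\gamma$, with $\Psi_j=\mathrm{id}$ for $j<j_0$, that satisfy:

\smallskip
\noindent$(\mathrm P_j)$ \emph{For $x_1\in K_n$ and $x\in\frac12I_j(x_1)$, put $\Delta_i=a_i^+(\Psi_jx)-a_i^-(x)$. Then the $r$-component of $\Delta_n$ is zero, and $|\Delta_i|\le e^{2\kappa i}/\Lambda_i(x_1)$ for $n_0\le i\le n$.}

\smallskip
\emph{Stage $j$.} Let $U_j$ be the union of the intervals $I_j(x_1)$, $x_1\in K_n$. On each of its components use the coordinate $r=r(a_n^-(x))$, and put
\[
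\delta(r)=r(a_n^-(x))-r(a_n^+(\Psi_{j-1}x)).
\]
The following estimates hold on $I_j(x_1)$, with $\Lambda_i=\Lambda_i(x_1)$. By $(\mathrm P_{j-1})$ followed by $B$ more steps, or by \eqref{base} if $j=j_0$, we have $|\delta|\lesssim1/\Lambda_n$. By \eqref{stable} and \eqref{factor}, the plus orbit has clearances and derivatives comparable to those of the minus orbit.

The forces defining $T_0,\dots,T_n$ have $C^d$ norm $\lesssim1$, by the bound \eqref{hj} below for the earlier stages. So Lemma \ref{shadow} shows that the curves $a_i^\pm$ are graphs with $C^d$ norm $\lesssim1$. It also shows that the change of coordinate from $r(a_i^\pm)$ to $r(a_k^\pm)$ has derivative $\asymp\Lambda_k/\Lambda_i$, and $l$th derivative $\lesssim(\Lambda_k/\Lambda_i)^l$ for $l\le d$.

The two curves have the same $r$-coordinate at time $n-B$, or the same parameter $x$ if $j=j_0$. Hence $\|\delta\|_{C^d}\lesssim1$. Interpolating between this and the $C^0$ bound gives
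\[
\|\delta\|_{C^2}\lesssim\Lambda_n^{-1+2/d}.
\]
On each component of $U_j$ take a compactly supported cutoff $\chi(r)$. Let it equal $1$ at distance at least $\varrho/2$ from the ends, with $|\chi^{(l)}|\le C\varrho^{-l}$ for $l\le d$. Define $\Psi_j$ on $U_j$ by
\[
r(a_n^+(\Psi_jx))=r(a_n^+(\Psi_{j-1}x))+\chi(r)\delta(r),
\]
and put $\Psi_j=\Psi_{j-1}$ elsewhere. The derivative of $\Psi_j\circ\Psi_{j-1}^{-1}$ differs from $1$ by at most $\Lambda_n^{-1/2}$, so $\frac12\le\Psi_j'\le2$.

We check $(\mathrm P_j)$. The first claim holds by construction. Passing from $\Psi_{j-1}$ to $\Psi_j$ moves $a_i^+$ by $\lesssim1/\Lambda_n$, so $|\Delta_i|\le e^{-\lambda i/2}$ for $n_0\le i\le n$. For $i\le n_0$ both orbits stay near $O$, so $\sum_{0\le i\le n_0}|\Delta_i|\le C$. By \eqref{factor}, $\Delta_i=\bar D\Delta_0$, where $\bar D$ has comparable entries of one sign and
\[
\|\bar D\|\asymp\Lambda_i,\qquad |\det\bar D|\le Ce^{C\eps i}/\cos\varphi_i\le Ce^{(C\eps+\kappa)i}.
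\]
Since $\Delta_n$ is vertical, the components of each earlier $\Delta_i$ have opposite signs. Therefore $|\Delta_0|\ge c\|\bar D\|\,|\Delta_i|/|\det\bar D|$. This proves $(\mathrm P_j)$.

\smallskip
\emph{The force $h_j$.} In the coordinate $r(a_j^+)$, write $\Psi_j\circ\Psi_{j-1}^{-1}=\mathrm{id}+\delta_j$. Put $D=\Lambda_n/\Lambda_j$. Rescaling the estimate for $\chi\delta$ gives
\begin{equation}\label{gain}
|\delta_j^{(l)}|\lesssim D^{l-1}\Lambda_n^{-1+2/d}=D^{l-2}\,\frac{\Lambda_n^{2/d}}{\Lambda_j}\quad(l\le2),\qquad \|\delta_j\|_{C^d}\lesssim D^{d}.
\end{equation}
The factor $1/\Lambda_j$ is what we gain by steering in flight $j$ rather than in the first flight. We take $B$ so large that $D\ge\Lambda_n^{9/10}$, and $d$ so large that $\Lambda_n^{2/d}\le e^{\lambda j/4}$.

Apply Lemma \ref{steer} to the force $F^{(\lfloor2\kappa j\rfloor)}$, the curves $a_j^+(\Psi_{j-1}U_j)$, the function $\delta_j$, and the width $\beta_j=e^{-\lambda n/2}\ge1/D$. Its injectivity hypothesis is verified in the next subsection. For small $\kappa$ we obtain $h_j$ with
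\begin{equation}\label{hj}
\|h_j\|_{C^0}\le\Big(\inf_{K_n}\Lambda_n\Big)^{-3/2}\le e^{-\lambda Bj},\qquad
\|h_j\|_{C^2}\le e^{-\lambda j/2},\qquad \|h_j\|_{C^d}\le e^{C_2j}.
\end{equation}
The constant $C_2=C_2(Q,B,d)$ does not depend on $\kappa$. Indeed, all factors hidden in $\lesssim$ are at most $e^{j}$ once $\kappa$ is small.

\subsection{The corrections do not interfere}
Let $x\in K_{Bj_1}$, where $j_1=\infty$ means $x\in K$. We define two \emph{model halves} of $x$. Each begins with a tangent flight and ends with flight $Bj_1$.
\begin{itemize}
\item The minus half consists of the flights from the points $a_i^-(x)$.
\item In the plus half, for $i\le j_1$, flight $i$ goes from $a_i^+(\Psi_{i-1}x)$ to $a_{i+1}^+(\Psi_ix)$, and it is steered if $i\ge j_0$. For $i>j_1$ it is the unsteered flight from $a_i^+(\Psi_{j_1}x)$.
\end{itemize}
By the properties $(\mathrm P_j)$, every flight $i$ other than the tangent flight has clearance at least $c'e^{-\kappa i}$. Also $\prod_{l\le i}\cos\varphi_l\ge c'e^{-Ci}$. Every point in the image of the map $\Xi$ of stage $j$ is within $C\beta_j$ of the window of flight $j$ of a model plus half with $j_1=j$.

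\begin{lemma}\label{avoid}
Let $j_0\le j\le j_1$. Let $\sw$ be a model half of $x\in K_{Bj_1}$, and suppose that $i+3j\le Bj_1$ and $j>2\kappa i$. Let $\zeta$ be a point in the window of flight $j$ of the model plus half $\sw'$ of $x'\in K_{Bj}$. Then flight $i$ of $\sw$ does not pass within $C\beta_j$ of $\cI\zeta$. If it passes within $C\beta_j$ of $\zeta$, then $\sw$ is a plus half, $i=j$, and $|x-x'|\le e^{-\lambda Bj/3}$.
\end{lemma}

\begin{proof}
We use induction on $j$. Put $G=F^{(\lfloor j/2\rfloor)}$. Consider a flight of $\sw$ with index $k\le i+j+n^+$, or a flight of $\sw'$ with index $k\le j$, and let $j_0\le l\le j/2$. If $l\le2\kappa k$, then $h_l$ is part of the force that defines this flight. If $l>2\kappa k$, the induction hypothesis applies, because $k+3l$ does not exceed the last index of the half. In that case the flight meets $\supp h_l$ only if it is the flight that $h_l$ steers.

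So each of these flights is a trajectory of $G$ plus some corrections with $l>j/2$. For a steered flight we may use here the correction that Lemma \ref{steer} gives on a short arc around it. By \eqref{hj}, these forces are within $C\beta_j$ of $G$ in $C^0$, and within $Ce^{-\lambda j/4}$ in $C^1$.

Suppose that $\sw$ passes near $\zeta$ or $\cI\zeta$. Follow $\sw'$ backward from $\zeta$. Its clearances are at least $c'e^{-\kappa j}$, and the norm of the derivative is at most $e^{Cj}$, with $C$ independent of $B$. Follow $\sw$ backward in the first case and forward in the second. By Lemma \ref{shadow}, the two trajectories stay within $e^{Cj}\beta_j\ll e^{-\lambda Bj/3}$ of each other until one of them enters its tangent flight. By \eqref{stable}, the corresponding flight of the other one then has clearance at most $e^{-j}$.

In the case of $\cI\zeta$, this is flight $i+j+n^++1$ of $\sw$. We get $c'e^{-\kappa(i+j+n^++1)}\le e^{-j}$, which contradicts $j>2\kappa i$.

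In the case of $\zeta$, the regular flights of $\sw'$ up to index $j$, and those of $\sw$ up to index $i$, all have clearance greater than $e^{-j}$. So the two halves reach their tangent flights together. The tangent flights through $\gamma$ and through $\cI\gamma$ end at different points of $M$. Hence $\sw$ is a plus half, $i=j$, and $|x-x'|\le e^{-\lambda Bj/3}$.
\end{proof}

This proof uses $h_j$ only on short arcs. So at stage $j$ we may apply the lemma with $i=j=j_1$. It shows that the image of $\Xi$ is disjoint from the reversed image. It also shows that two points with the same image lie over parameters at distance $O(e^{-\lambda Bj/3})$. By Lemma \ref{shadow}, they then lie over one smooth arc of $a_j^+$ of length at most $e^{-j}$, and $\Xi$ is injective there. This verifies the hypothesis of Lemma \ref{steer} and completes the induction.

\begin{proof}[Proof of Proposition \ref{palin}]
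Put $F_*=F_0+\sum_jh_j$. By \eqref{hj} and interpolation, the series converges in $\cF$ if $\alpha_0$ is small, and $F_*\in\cU$ if $j_0$ is large. As $j_0\to\infty$, we have $F_*\to F_0$ and $\gamma$ shrinks to $x_0$. This gives (i). It also gives (iv) with $b=b(F_0,x_0)$, by \eqref{local}.

Let $x\in K$. By Lemma \ref{avoid}, flight $i$ of a model half of $x$ meets $\supp h_j$ with $j>2\kappa i$ only where $h_j$ steers it. So the model halves are the true halves of $x$ for $F_*$. Now (ii) follows from $(\mathrm P_j)$, the definition of $K$, \eqref{DT} and \eqref{factor}.

For (iii) we first estimate the discarded sets. Let $x\in K_{l-1}\setminus K_l$. Then $\Lambda_l(x)\le Ce^{(C_1+\kappa)l}$. By Lemma \ref{shadow} and \eqref{stable}, every $x'$ within $e^{-(C_1+2)l}$ of $x$ satisfies
\[
\cl(a_l^-(x'))\le2e^{-\kappa l}\qquad\text{or}\qquad\Lambda_l(x')\ge ce^{C_1l}.
\]
The first condition holds on a set of length at most $Ce^{-\kappa l}|\gamma|$, by Lemma \ref{known}(a) applied to $a_{n_0}^-(\tilde\gamma)$. The curve $a_l^-(\tilde\gamma)$ has at most $C^l$ smooth components, each of bounded length, and $|\gamma|\ge c'\Theta^{-n_0/2}$. So the second condition holds on a set of length at most $e^{-l}|\gamma|$, if $C_1$ is large. Hence $K_{l-1}\setminus K_l$ is contained in a union $Y_l\subset\gamma$ of at most $e^{(C_1+2)l}$ intervals, with $|Y_l|\le Ce^{-\kappa l}|\gamma|$.

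By \eqref{hj}, both $\Lambda_{n_0}\|F_*-F_0\|_{C^0}$ and $n_0\|F_*-F_0\|_{C^1}$ tend to $0$ as $j_0\to\infty$. Take a force near $F_*$ and a small $p$. By Lemma \ref{shadow}, the reversed pasts of the flights $(x,p)$, $x\in\gamma$, follow $a_i^-(x)$ up to index $n_0$. There they form one unstable curve $W$ near $O$, with $|W|\ge\delta_0$. The map $\gamma\to W$ has bounded distortion. The Jacobian accumulated up to that time is constant on $\gamma$ up to a bounded factor; let $m^+$ be $|\gamma|$ times its value at $x_0$ for $F_0$. For $k\ge n^-+n_0$ and $Y\subset\gamma$ with image $Y'\subset W$,
\[
\nu_k^p(Y)\asymp m^+\int_{Y'}\cJ_{k'}\,|dz|,\qquad k'=k+1-n^--n_0 .
\]
Lemma \ref{trace} gives $\nu_k^p(\gamma)\asymp m^+$. Apply the same lemma to $Y_l$ with $C_3l$ iterates, where $\vartheta^{C_3}\le e^{-C_1-3}$. This gives
\[
\nu_k^p(Y_l)\le Cm^+e^{CC_3\eps l}e^{-\kappa l}\le Cm^+e^{-\kappa l/2}.
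\]
The sum over $l>n_0$ is at most $\eta m^+$ if $j_0$ is large.

For the arc $\cI\gamma$ the reversed pasts follow $a_i^+(x)$. By \eqref{base} the same argument applies, with another constant $m^-$. Put $m=m^++m^-$.
\end{proof}

\section{The response near a palindromic force}

We have no control of the part of \eqref{response} that comes from $\Gamma\setminus\bar\gamma$, and it could cancel the contribution of $\bar\gamma$. We therefore compare two families of forces for which that part is the same, but for which the palindromes have different lengths.

Let $g$ and $\cU$ be as in Theorem \ref{lower}, with $\|g\|_{C^1}\le\frac12$. Shrink $\cU$ so that $|\hat\mu_F(g)-\hat\mu_F(g\circ\cI)|$ is bounded below on it. Apply Proposition \ref{palin} with a small $\eta$, to be fixed below. Subtract a constant from $g$ so that $\mu_{F_*}(f)=0$. Let $f^-$ be the integral of $g\circ\cI$ over a flight, and put
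\[
\bar f=\mu_{F_*}(f^-).
\]
Then $|\bar f|$ has a positive lower bound that does not depend on $\eta$.

For small $t>0$ put
\[
N=\lceil C_4\log(1/t)\rceil,\qquad n=2N,\qquad \sigma_1=t,\qquad\sigma_2=t^{1/R},\qquad w=\sigma_2^{1/10}.
\]
Here $C_4\ge4/\lambda$ is so large that $\vartheta^{N/2}\le t$, and $R=R(Q)>1$ is fixed below. We consider the path $G_u=F_*+uX$, $0\le u\le t$. The symbol $o(1)$ refers to $t\to0$ and is uniform in $u$.

\subsection{The contribution of the palindromes}
For the force $G_u$ and $\sigma\in\{\sigma_1,\sigma_2\}$, define
\[
\PP_k=\frac1\sigma\int_0^\sigma\nu_k^p|_{\bar\gamma}\,dp,\qquad
\cA(\sigma,u)=\sum_{k=0}^{n-1}\int\Phi\,\cV p\,d\PP_k .
\]
So $\sigma\PP_k$ is the restriction of $T^k\mu_0$ to the strip $\{x\in\bar\gamma,\ 0<p<\sigma\}$. By \eqref{thin}, $\PP_k$ has bounded mass.

\begin{lemma}\label{main}
There are $c_5,C_5>0$, depending only on $Q$, such that
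\[
c_5\log\frac1\sigma-\Big(\frac{C\eta}{|\bar f|}+o(1)\Big)N\le\frac{\cA(\sigma,u)}{m\,b\,\bar f}\le C_5\log\frac1\sigma+\Big(\frac{C\eta}{|\bar f|}+o(1)\Big)N .
\]
\end{lemma}

\begin{proof}
We use a uniform law of large numbers. Consider a standard family with $\cZ\le C$. Outside a set of measure $o(1)$, for all $0\le i\le i'\le n$,
\begin{equation}\label{lln}
\sum_{i\le l<i'}f(z_l)=o(N),\qquad \sum_{i\le l<i'}f^-(z_l)=(i'-i)\bar f+o(N).
\end{equation}
To see this, apply Lemma \ref{known}(b) and Chebyshev's inequality at the multiples of $\lfloor N^{9/10}\rfloor$. The means for $G_u$ tend to those for $F_*$, by Theorem \ref{upper}.

The measure $\PP_k$ is dominated by a standard family of bounded mass with $\cZ\le C/\sigma$. If $k<N/2$, its image at time $N$ has $\cZ\le C$. Then \eqref{lln} shows that the $k$th term of $\cA$ is $o(1)$. The terms with $k>n-\sqrt N$ contribute $O(\sqrt N)$ in total. From now on $N/2\le k\le n-\sqrt N$.

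\emph{Step 1: the past is typical.} Let $\cG'$ be obtained from the standard family $T^{k-i}\mu_0$ by keeping a bounded number of arcs of each curve. Then $\cZ(\cG')\le C$. By \eqref{thin} and Lemma \ref{known}(a), the trajectories that belong to $\cG'$ at time $k-i$ have $\PP_k$-measure at most
\begin{equation}\label{cond}
C\cZ(T^i\cG')\le C(\vartheta^i+|\cG'|).
\end{equation}
Put $w_1=e^{-\sqrt N}$. For each $i\ge\sqrt N$, apply \eqref{cond} to the points with clearance less than $w_1$. The total over $i$ is $o(1)$. For $i=\lceil\sqrt N\rceil$, apply it also to the whole curves that contain a point whose past violates \eqref{lln}. Sums over the past vary by a bounded amount along such a curve, so this family has mass $o(1)$.

Finally suppose that $x\in\bar K$ and $1\le i<\sqrt N$. Then flight $k-i$ has clearance at least $w_1$, by Proposition \ref{palin}(ii) and Lemma \ref{shadow}.

Call a point $z$ of the strip \emph{good} if $x(z)\in\bar K$, all its past flights have clearance at least $w_1$, and its past satisfies \eqref{lln}. By Proposition \ref{palin}(iii), the other points have $\PP_k$-measure at most $\eta m+o(1)$.

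\emph{Step 2: the future repeats the past.} Let $z$ be good, and put $x=x(z)$. Let $L$ be the first time at which the norm of the derivative along the reversed past of $z$ exceeds $e^{-N^{3/4}}/\sigma$. It exceeds this value by a factor at most $C/w_1$. Also $L\le\lambda^{-1}\log(1/\sigma)\le N/4$.

The flight from $z$ is within $C'\sigma$ of the tangent flight of $x$, and $\|G_u-F_*\|_{C^1}\le\sigma$. By Lemma \ref{shadow}, the past of $x$ under $F_*$ shadows that of $z$ for $L$ flights, with comparable clearances and derivatives. By Proposition \ref{palin}(ii),
\begin{equation}\label{length}
c\log(1/\sigma)\le L\le C\log(1/\sigma),
\end{equation}
and the future of $x$ shadows its reversed past, again with comparable clearances and derivatives.

Let $V$ be the arc through $z$ that the condition $0<p<\sigma$ cuts from its curve in the family $T^k\mu_0$. Apply Lemma \ref{shadow} once more, now along the future of $x$. Every point of $V$ shadows that future for $L+O(1)$ flights. Reversing a flight turns $f^-$ into $f$. Hence, on all of $V$,
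\[
\sum_{k\le l<k+i}f(z_l)=i\bar f+o(N)\qquad(0\le i\le L).
\]

\emph{Step 3: afterwards the future is typical.} By \eqref{thin}, the arcs $V$ shorter than $\sigma/N$ have $\PP_k$-measure $O(1/N)$. Consider any other arc that contains a good point, and let $L$ be the time attached to one such point. Up to a bounded change of $L$, the image $T^LV$ is a smooth curve of length at least $e^{-2N^{3/4}}$, and $T^L$ has bounded distortion on $V$. The intermediate images are much shorter than the homogeneity strips they meet, so each step adds at most one cut.

The normalized image measure therefore has $\log\cZ\le3N^{3/4}$. After $O(N^{3/4})$ further steps it has $\cZ\le C$, and \eqref{lln} applies to it. So, outside a fraction $o(1)$ of $V$,
\[
\Phi=\bar f\,\pi_k(L)+o(1),\qquad \pi_k(L)=\frac1N\,\#\big([k,k+L)\cap[N,n)\cap\mathbb Z\big).
\]

\emph{Step 4: summation.} The function $\pi_k(L)$ is nonnegative and nondecreasing in $L$, and $\sum_k\pi_k(L)=L$ for each fixed $L\le N/2$. By Proposition \ref{palin}, $\PP_k$ has mass $\asymp m$, and $\cV p/b\in[\frac12,2]$. Bound $L$ from both sides by \eqref{length} and sum over $k$. The excluded points contribute at most $(C\eta m|b|+o(1))N$.
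\end{proof}

\subsection{Moving the grazing curve}
We now bend the trajectories near $\bar\gamma$ toward the scatterer by a distance $s$, in such a way that those which still miss it return exactly to their old course.

\begin{lemma}\label{bend}
For $0\le s\le\sigma_2$ there are smooth paths $u\mapsto G_u^s$ in $\cB$ such that $G^s_u\to F_*$ and $\partial_uG^s_u\to X$ in $\cF$ as $t\to0$, and
\[
\frac d{du}\cE(G^s_u)=\mathcal D(u)+\sum_{k=0}^{n-1}\int_{\bar\gamma}\Phi\,\cV p\,d\nu_k^s+o(1).
\]
These statements are uniform in $s$ and $u$. The function $\mathcal D$ does not depend on $s$, and the integrals are computed for the path $G_u$.
\end{lemma}

\begin{proof}
Near the boundary arc under $\gamma$, use as coordinates the arclength $x$ of the nearest boundary point and the signed distance $p$. An unoriented line element nearly parallel to the boundary is given by $(x,p,\xi)$, where $\xi=dp/dx$. The trajectories of a reversible force $G$, continued through the scatterer, are the integral curves of
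\[
\mathsf D=\partial_x+\xi\,\partial_p+\hat G\,\partial_\xi .
\]
Here $\hat G\asymp1$ is an invertible affine function of $G$ with smooth coefficients.

Let $Z$ be the $w$-neighborhood of $\gamma\times\{(0,0)\}$. Choose a function $H$ supported in $Z$, equal to $-1$ on the $w/2$-neighborhood, with $\|H\|_{C^l}\le Cw^{-l}$ for $l\le5$. Let $\Upsilon_s$ be the flow of the contact vector field
\[
-H_\xi\,\partial_x+(H-\xi H_\xi)\,\partial_p+(H_x+\xi H_p)\,\partial_\xi .
\]
It preserves the plane field $dp=\xi\,dx$. So it carries the trajectories of $G$ to those of the reversible force $G^s$ defined by
\[
\hat G^s\circ\Upsilon_s=\mathsf D(\xi\circ\Upsilon_s)\big/\mathsf D(x\circ\Upsilon_s).
\]
Since $\|\Upsilon_s-\mathrm{id}\|_{C^4}\le Csw^{-5}\le Cw^5$, the convergence statements follow. Outside $Z$ the flow is the identity. Near $\gamma$ it is the translation $p\mapsto p-s$.

Compare \eqref{response} for the paths $G^s_u$ and $G_u$. The integrands in the first integral agree on orbits that avoid $Z$. By \eqref{bulk}, the other orbits have measure $O(nw)$, and the integrands have $L^{3/2}$ norm $O(n)$. So the first integrals differ by $O(n(nw)^{1/3})=o(1)$.

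In the boundary terms, discard the points $x$ within $Cw$ of the ends of $\bar\gamma$. Discard also the trajectories that enter $Z$ anywhere other than at the near-tangency under consideration. By \eqref{graze}, which also holds on $\bar\gamma$ for the distance $p=s$, the discarded set has length $O(nw)$. Since $\rho_k\le e^{C\eps n}$, its total contribution is
\[
O(n^2e^{C\eps n}w)=o(1),
\]
provided that $\eps$ is small in terms of $C_4$ and $R$.

For the remaining $x\notin\bar\gamma$ the two paths give the same integrand and the same measure. For the remaining $x\in\bar\gamma$, the trajectory of $G_u^s$ tangent at $x$ is the image under $\Upsilon_s$ of the trajectory of $G_u$ with coordinates $(x,s)$. These two trajectories have the same collisions, and so do their neighbors that miss the scatterer. Hence they have the same values of $\rho_k$, $\varpi$ and $\cV p$. They spend time $O(w)$ in $Z$, so their values of $\Phi$ differ by $O(w)$.

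The lemma follows, with $\mathcal D(u)$ equal to the right side of \eqref{response} for $G_u$ and with $\Gamma$ replaced there by $\Gamma\setminus\bar\gamma$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{lower}]
Take $R=2C_5/c_5$. It depends only on $Q$, so the last restriction on $\eps$ does too. Then fix $\eta$ small in terms of $C_4$, $c_5$ and the lower bound for $|\bar f|$. By Lemma \ref{main}, for small $t$ and all $u\in[0,t]$,
\[
\frac{\cA(\sigma_1,u)-\cA(\sigma_2,u)}{m\,b\,\bar f}\ge\frac{c_5}4\log\frac1t .
\]
Put $\Delta(s)=\cE(G_t^s)-\cE(G_0^s)$. By Lemma \ref{bend},
\[
\frac1{\sigma_1}\int_0^{\sigma_1}\Delta(s)\,ds-\frac1{\sigma_2}\int_0^{\sigma_2}\Delta(s)\,ds
=\int_0^t\big[\cA(\sigma_1,u)-\cA(\sigma_2,u)\big]du+o(t).
\]
So there is $s\in[0,\sigma_2]$ with $|\Delta(s)|\ge c't\log(1/t)$, where $c'>0$ does not depend on $t$. Put $F=G_0^s$. It lies in $\cU$ for small $t$.

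We have $\|G_t^s-(F+tX)\|_{C^1}=o(t)$. By \eqref{approx} and the proof of Theorem \ref{upper},
\[
\mu_{F+tX}(f)-\mu_F(f)=\Delta(s)+o(t\log(1/t)).
\]
The mean free path changes by $O(t\log(1/t))$, and $\mu_F(f)\to\mu_{F_*}(f)=0$. Therefore
\[
\hat\mu_{F+tX}(g)-\hat\mu_F(g)=\frac{\Delta(s)}{\mu_{F+tX}(\tau)}+o(t\log(1/t)).
\]
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For an integer $l\ge2$, consider the set of $F\in\cB_g$ for which there is $t\in(0,1/l)$ with $F+tX\in\cB$ and
\[
|\hat\mu_{F+tX}(g)-\hat\mu_F(g)|>l\,\omega(t).
\]
It is open by Theorem \ref{upper}, and dense in $\cB_g$ by Theorem \ref{lower}. Take the intersection over $l$. For the last statement take $\omega(t)=t$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{field} and \ref{entropy}]
Take $g=\be\cdot\bv$, $X=F_\be$ and $\omega(t)=t$. The map $(F,E)\mapsto F+EX$ is continuous and open. So the preimage of the exceptional subset of $\cB_g$ in Theorem \ref{generic} is meager in $\cF\times\mathbb R$. The Kuratowski--Ulam theorem gives Corollary \ref{field}.

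By (A3), $F_\theta\circ\cI=-F_\theta$. So if the entropy production is nonzero, then $\hat\mu_F$ is not invariant under $\cI$. Such an $F$ lies in $\cB_g$ for some $g$ in a fixed countable family of smooth functions that is dense in $C^0$. Removing the countably many meager exceptional sets gives Corollary \ref{entropy}.
\end{proof}

\end{document}
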